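\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Asc}{Asc}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
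\newcommand{\fw}{\mathfrak w}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\ms}{\mathsf}
\newcommand{\bk}{\mathbf k}
\newcommand{\sm}{\smallsetminus}

\begin{document}
\title{Supercuspidal characters and endoscopy\\ without the exponential map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a tamely ramified connected reductive group over a finite extension $F$ of $\Q_p$, where $p$ does not divide the order of the Weyl group. We prove that Kaletha's supercuspidal $L$-packets for $G$ are stable and satisfy the endoscopic character identities attached to the toral part of the centralizer of the parameter. For regular parameters these are all the identities of standard endoscopy. Fintzen, Kaletha and Spice obtained these results when the exponential map converges on all topologically nilpotent elements, which bounds the ramification of $F$ in terms of $p$. We impose no such condition. The proof rests on a character formula in terms of Green functions, and on a description of each step of Yu's construction by Fourier transforms and Harish-Chandra descent.
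\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$ and $G$ a connected reductive $F$-group that splits over a tame extension. When $p$ does not divide the order of the absolute Weyl group $W$, Kaletha \cite{Kal19,Kal21} attaches an $L$-packet to every supercuspidal parameter $\varphi$. Its members come from the twisted Yu construction of Fintzen, Kaletha and Spice \cite{FKS}. The same authors computed the characters of these representations \cite[Theorem 4.3.5]{FKS}, and deduced that the packets are stable and satisfy a family of endoscopic character identities \cite[Theorem 4.4.4]{FKS}.

These two theorems carry a hypothesis that the construction of the packets does not: the exponential map must converge on all topologically nilpotent elements of the Lie algebra. The sufficient condition given in \cite{FKS} is $p\ge(2+e)n$, where $e$ is the ramification degree of $F/\Q_p$ and $n$ is the dimension of a faithful representation of $G$. If $e\ge p-1$, for instance if $F$ contains the $p$-th roots of unity, the hypothesis fails for every non-trivial $G$. The purpose of this paper is to remove it.

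Our first result, Theorem \ref{thm:char}, is a formula for the character of the supercuspidal representation attached to a non-singular pair $(S,\theta)$. It assumes only $p\nmid|W|$ and holds at all regular semisimple elements. At an element with topological Jordan decomposition $\delta_0\delta_+$, the normalized character is
\[
e(G)e(L)\,\varepsilon(T_G-T_L)\sum_{k:S\to L}\Delta_{II}(k^{-1}\delta_0)\,\theta(k^{-1}\delta_0)\,\Phi_k(\delta_+),
\]
where $L$ is the connected centralizer of $\delta_0$. The roots of unity are those of \cite{FKS}. The function $\Phi_k$ is a normalized Green function, which depends on $\theta$ only through its restriction to $S(F)_{0+}$. It takes the place of the Fourier transform of an orbital integral evaluated at $\log\delta_+$.

Our second result, Theorem \ref{thm:endo}, is that \cite[Theorem 4.4.4]{FKS} holds for every $F$, as soon as $p\nmid|W|$. Thus every supercuspidal $L$-packet is stable across inner forms, and the endoscopic character identity holds for every element of the subgroup $\widehat S^\Gamma$ of the centralizer of $\varphi$. For regular $\varphi$ this subgroup is the whole centralizer. The result is also new for unramified $F$ and small $p$. For example, it applies to $E_8$ over $\Q_p$ for $p\ge11$, where the bound above requires $p\ge744$.

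Both results follow from Theorem \ref{thm:main}, which says that Green functions obey the transfer identity that Waldspurger proved for Fourier transforms of orbital integrals. Let us describe its proof. We replace the logarithm by an algebraic map $\ell$ from the group to its Lie algebra, obtained as the gradient of a class function. A single Weyl-invariant Laurent polynomial then provides compatible maps for $G$, its centralizers and its endoscopic groups. The price is that $\theta\circ\ell^{-1}$ is not a character, so no single orbit can describe the representation. Instead we follow Yu's tower one step at a time. For a step $M\subset L$, with $\phi$ the last character of the tower, we prove that the Green functions are related by
\[
Q^L=\phi\cdot\bigl(\cF\circ\Asc\circ\cF^{-1}\bigr)(Q^M).
\]
Here $\cF$ is the Fourier transform and $\Asc$ is the transpose of Harish-Chandra descent from $\fl$ to $\fm$ near the generic element. Each operation on the right commutes with endoscopic transfer. A similar recursion handles depth zero, and it does not require the finite Lie algebra of $S$ to contain a regular element. We use neither homogeneity theorems nor the expansions of Spice \cite{Spi21} on which \cite{FKS} relies.

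Several of the ideas have earlier sources. Maps like $\ell$ go back to Bardsley and Richardson \cite{BR85}. Kazhdan and Varshavsky \cite{KV06} named them quasi-logarithms and used them in place of the logarithm to study endoscopy in depth zero; see also \cite{BV21} for stability in depth zero. The link between positive-depth types and orbits near a generic element is the theme of Murnaghan--Kirillov theory \cite{AD04,KM03}. Moving the point of the building in a Weil representation is a device used in \cite{AFMO}. Chan and Oi \cite{CO25} introduced positive-depth Green functions for unramified tori through Deligne--Lusztig induction. The passage from a Lie algebra identity to the character identities in \S\ref{sub:endo} follows the plan of \cite[\S6.3]{Kal19}, which builds on \cite{DR09,DS18}.

Recent work has improved \cite{FKS} in other directions. Takaya \cite{Tak26} extended the twisted construction to $p=2$. Fintzen and Kaletha \cite{FK26} explained its sign character by double covers and gave a character formula at shallow elements. Cotner and Feng \cite{CF26} compared Kaletha's parameters with those of Fargues and Scholze when $p\nmid|W|$; they obtain equality on inertia in general, and full equality when $S$ is maximally unramified. Together with \cite{Fu24}, this offers another route to stability in that case. As far as we know, none of these papers gives the character identities beyond the range of \cite{FKS}.

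We do not treat fields of positive characteristic or, as in \cite{FKS}, elements of the centralizer outside $\widehat S^\Gamma$. We fix the base point of a packet by the vanishing of a splitting invariant. In the range of \cite{FKS} this is the base point given by the generic representation; we do not prove genericity outside that range.

\section{Notation}

Throughout, $F$ is a finite extension of $\Q_p$ with $p\ne2$, residue field $\F$, absolute Galois group $\Gamma$ and wild inertia group $P_F$. We normalize $\ord$ by $\ord(F^\times)=\Z$. We fix a character $\Lambda$ of $F$ that is trivial on the maximal ideal and non-trivial on the ring of integers.

Let $L$ be a connected reductive $F$-group. We write $\fl$ for the $F$-points of its Lie algebra, $\rk L$ for its split rank, $e(L)$ for its Kottwitz sign and $D_L$ for the Weyl discriminant. We write $T_L$ for a minimal Levi subgroup of its quasi-split inner form. For tori $T_1,T_2$ of the same dimension, $\varepsilon(T_1-T_2)$ is the root number of $X^*(T_1)_\C-X^*(T_2)_\C$ with respect to $\Lambda$, in Langlands' normalization.

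All our groups split over tame extensions and have Weyl groups of order prime to $p$, so all their maximal tori are tame. The Moy--Prasad subgroups of $L(F)$ and $\fl$ are written $L_{x,\tau}$ and $\fl_{x,\tau}$, and $\fl_{x,\tau:\tau'}=\fl_{x,\tau}/\fl_{x,\tau'}$. The sets $L_{0+}=\bigcup_xL_{x,0+}$ and $\fl_{\tau+}=\bigcup_x\fl_{x,\tau+}$ are open and closed, and they meet a maximal torus $T$ and its Lie algebra in $T_{0+}$ and $\mathfrak t_{\tau+}$ \cite{AD02,AD04}.

For a root $\alpha$ we put $H_\alpha=d\alpha^\vee(1)$ and use the fields $F_\alpha\supset F_{\pm\alpha}$ as in \cite[\S2]{FKS}. If $\alpha$ is symmetric, $\kappa_\alpha$ is the sign character of $F_{\pm\alpha}^\times$ attached to $F_\alpha$. All $\chi$-data are tamely ramified. Given $a$-data and $\chi$-data for a root system $R$, we put
\[
\Delta_{II}(t)=\prod_{\alpha\in R/\Gamma,\ \alpha(t)\ne1}\chi_\alpha\Bigl(\frac{\alpha(t)-1}{a_\alpha}\Bigr).
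\]
Orbital integrals are normalized by $|D_L|^{1/2}$, and accordingly the term $\Delta_{IV}$ is omitted from transfer factors.

\section{Statement of Theorem \ref{thm:main}}\label{sec:stmt}

Let $G$ be a tame connected reductive group with $p\nmid|W|$. Let $(S,\theta)$ be a tame elliptic non-singular pair \cite[\S3.4]{Kal21}, and let $R$ be the root system of $S$ in $G$. We fix a Howe factorization (\cite[Proposition 3.6.7]{Kal19}; see also the proof of \cite[Lemma 4.3.3]{FKS}). It consists of $\Gamma$-stable Levi subsystems $R_0\subset\dots\subset R_d=R$, real numbers $0<r_0<\dots<r_{d-1}$, and a factorization $\theta=\phi_{-1}\phi_0\cdots\phi_d$, with the following properties.
\begin{itemize}
\item The character $\phi_{-1}$ of $S(F)$ has depth zero. For $i\ge0$, $\phi_i$ is a character of $D^i(F)$, where $D^i$ is the quotient of $S$ by the subtorus generated by the coroots of $R_i$.
\item For $0\le i<d$, the character $\phi_i$ has depth $r_i$ and is represented on $D^i(F)_{r_i}$ by an element $X_i$ of the dual Lie algebra. For $\alpha\in R_{i+1}\sm R_i$ the element $a_\alpha=\langle X_i,H_\alpha\rangle$ has valuation $-r_i$.
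\item Inertia preserves a positive system in $R_0$.
\end{itemize}
We complete the $a_\alpha$ to $a$-data for $R$ by choosing units for $\alpha\in R_0$. We allow $R_i=R_{i+1}$. Deleting a repetition, and multiplying the two characters involved, changes neither the groups $K_k$ nor the functions $w_k$ defined below.

\begin{dfn}
A \emph{model} is a pair $(L,k)$, where $L$ is a connected reductive $F$-group and $k$ is an $F$-isomorphism of $S$ onto a maximal torus of $L$ that identifies the roots of $L$ with a subset $R_L\subset R$, compatibly with coroots.
\end{dfn}

Every $\Gamma$-stable root subsystem of $R$ has a quasi-split model, unique up to isomorphism and stable conjugacy of $k$ \cite{Kot82}. The other models are inner forms of it, and every inner form occurs because $S$ is elliptic \cite[\S10]{Kot86}.

Let $(L,k)$ be a model and $x$ a point of the building of $kS$. Let $L^i\subset L$ be the twisted Levi subgroup with roots $R_L\cap R_i$. It maps to $D^i$, so $\phi_i$ is a character of $L^i(F)$. Let $J^{i+1}=(L^i,L^{i+1})(F)_{x,(r_i,r_i/2)}$, and let $\omega_i$ be the Weil--Heisenberg representation of $L^i(F)_{[x]}\ltimes J^{i+1}$ that Yu denotes by $\tilde\phi_i$ \cite[\S11]{Yu01}. On the group $K_k=kS(F)L^0_{x,0}J^1\cdots J^d$ define
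\[
w_k(g_0g_1\cdots g_d)=\prod_{i=0}^d\phi_i(g_0\cdots g_i)\cdot\prod_{i=0}^{d-1}\tr\omega_i(g_0\cdots g_i\ltimes g_{i+1}),
\]
where $g_0\in kS(F)L^0_{x,0}$ and $g_i\in J^i$. This is the character of a representation of $K_k$ \cite[\S4]{Yu01}.

Let $\ms L^0$ be the reductive quotient of $L^0_{x,0}$. Since $kS$ is maximally unramified in $L^0$, it determines a maximal torus $\ms S\subset\ms L^0$, and $kS(F)\cap L^0_{x,0}$ is the parahoric subgroup of $kS(F)$ \cite[\S\S3.1, 3.4]{Kal19}. The quotient of $S(F)$ by its parahoric subgroup has no $p$-torsion. Hence a topologically unipotent $u\in K_k$ has a unipotent image $\bar u\in\ms L^0(\F)$.

\begin{dfn}
Let $q_k$ be the function on $L(F)$ given by
\[
q_k(u)=(-1)^{\rk L^0-\rk S}\,Q^{\ms L^0}_{\ms S}(\bar u)\,w_k(u)
\]
for topologically unipotent $u\in K_k$, and by zero elsewhere. Here $Q^{\ms L^0}_{\ms S}$ is the Green function of \cite{DL76}. The \emph{Green function} of $(L,k)$ is the invariant distribution
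\begin{equation}\label{eq:Q}
Q_k(\psi)=\sum_{g\in L(F)/K_k}\int_{L(F)}\psi(gug^{-1})q_k(u)\,du,\qquad\psi\in C_c^\infty(L(F)).
\end{equation}
We add a superscript $L$ to $K_k,w_k,q_k,Q_k$ when necessary.
\end{dfn}

We move to the Lie algebra by means of the next result, which is proved in \S\ref{sub:log}.

\begin{pro}\label{pro:log}
One can attach to each model a non-degenerate invariant symmetric bilinear form $B$ on $\fl$ and an $L$-equivariant $F$-morphism $\ell:L\to\operatorname{Lie}(L)$ with the following properties.
\begin{enumerate}
\item The pull-backs of $B$ and $\ell$ to $S$ are independent of the model, and are $W$-invariant and $W$-equivariant respectively. The integers $B_\alpha=\frac12B(H_\alpha,H_\alpha)$ are prime to $p$. If $M\supset kS$ is a twisted Levi subgroup or the connected centralizer of an element of $kS(F)$, then $B$ and $\ell$ restrict to those of $M$.
\item The annihilator of $\fl_{x,\tau}$ under $\Lambda\circ B$ is $\fl_{x,(-\tau)+}$.
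\item The map $\ell$ is a bijection $L_{0+}\to\fl_{0+}$ that carries Haar measure to Haar measure. For $\tau>0$ it maps $L_{x,\tau}$ onto $\fl_{x,\tau}$ and induces the Moy--Prasad isomorphism onto $\fl_{x,\tau:2\tau}$. For $g\in L_{x,\tau}$ and $h\in L_{x,\tau'}$ with $\tau,\tau'\ge0$, the element $\ell(gh)-\ell g-\ell h$ lies in $\fl_{x,\tau+\tau'}$. If $\tau=\tau'>0$ it is congruent to $\frac12[\ell g,\ell h]$ modulo $\fl_{x,2\tau+}$.
\item Let $M\supset kS$ be a twisted Levi subgroup, $\fn=\fm^\perp$, and $x$ a point of the building of $M$. If $m\in M_{x,0}$, $h\in L_{x,\tau}$ with $\tau>0$, and $\ell h\in\fm_{x,2\tau}+\fn_{x,\tau}$, then $\ell(mh)\in\ell m+\fm_{x,2\tau}+\fn_{x,\tau}$.
\item If $\alpha$ is a root of a maximal torus $T$ and $u\in T_{0+}$, then $d\alpha(\ell u)=c\,(\alpha(u)-1)$ with $\ord(c-1)>0$.
\end{enumerate}
\end{pro}

In this proposition $x$ is an arbitrary point of the building. We use $\ell$ to regard functions and distributions on $L_{0+}$ as living on $\fl_{0+}$, and we extend them by zero to $\fl$. Lie algebras carry their self-dual measures, and groups carry the corresponding Haar measures. We put $\cF\psi(Z)=\int\psi(Y)\Lambda(B(Y,Z))\,dY$, and write $\gamma_\Lambda(\fl)$ for the Weil index of $\Lambda(\frac12B(Y,Y))$. Using $B$ we regard $X_i$ as an element of $\fs_{-r_i}$. The elements $b_\alpha=a_\alpha/B_\alpha$ are again $a$-data, and $b_\alpha=d\alpha(X_i)$ for $\alpha\in R_{i+1}\sm R_i$.

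\begin{lem}\label{lem:special}
Write $\operatorname{Lie}(L^{i+1})(F)=\fm\oplus\fn$ with $M=L^i$, and let $r=r_i$. Then $J^{i+1}=\ell^{-1}(\fm_{x,r}+\fn_{x,r/2})$. Yu's homomorphism from $J^{i+1}$ to the Heisenberg group $V\times\mu_p$ of $V=\fn_{x,r/2:r/2+}$ is
\[
h\mapsto\bigl(\overline{\ell h},\ \Lambda(B(X_i,\ell h))\bigr).
\]
\end{lem}
\begin{proof}
Proposition \ref{pro:log}(3) gives the first claim. It also shows that the formula defines a homomorphism extending Yu's character $\hat\phi_i$, both over $F$ and over a splitting field. Yu's homomorphism is the restriction of the one over a splitting field that sends the root subgroups into $V\times\{1\}$ \cite[Lemma 10.1, Proposition 11.4]{Yu01}. By equivariance $\ell$ maps each root subgroup into its root space, which is orthogonal to $X_i$. So the two homomorphisms agree.
\end{proof}

Let $s\in\widehat S^\Gamma$ and $R_H=\{\alpha\in R:\alpha^\vee(s)=1\}$. For a model $(L,k)$, the quasi-split model $(L_H,k_H)$ with roots $R_L\cap R_H$ is an endoscopic group of $L$. Let $\Delta$ be a transfer factor for $(\fl_H,\fl)$, in any normalization. On a fixed pair of tori identified by an admissible isomorphism, $\Delta(Y_H,Y)$ is a constant multiple of $\prod\kappa_\alpha(d\alpha(Y)/b'_\alpha)$. Here $b'$ is any set of $a$-data and the product is over the symmetric $\Gamma$-orbits of roots outside $L_H$. Therefore, for $k'$ stably conjugate to $k$, the number
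\begin{equation}\label{eq:Delta0}
\Delta^\circ(k')=\Delta(k_HY,k'Y)\prod_{\alpha\in(R_L\sm R_H)_{\rm sym}/\Gamma}\kappa_\alpha\bigl(d\alpha(Y)/b_\alpha\bigr)
\end{equation}
does not depend on the regular element $Y\in\fs$.

\begin{thm}\label{thm:main}
Let $(L,k)$ be a model.
\begin{enumerate}
\item The sum \eqref{eq:Q} has finitely many non-zero terms. The distribution $Q_k$ is a locally integrable function that is locally constant on the regular semisimple set.
\item If $\psi\in C_c^\infty(\fl)$ and $\psi^H\in C_c^\infty(\fl_H)$ have matching orbital integrals, then
\[
\gamma_\Lambda(\fl)\sum_{k'}\Delta^\circ(k')\,Q^L_{k'}(\psi)=\gamma_\Lambda(\fl_H)\sum_{k_H'}Q^{L_H}_{k_H'}(\psi^H),
\]
where $k'$ and $k'_H$ run over the rational classes in the stable classes of $k$ and $k_H$.
\end{enumerate}
\end{thm}

The Weil indices are known. By a theorem of Kottwitz \cite[\S4.5]{Kal15},
\begin{equation}\label{eq:weil}
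\gamma_\Lambda(\fl)=\gamma_\Lambda(\fs)\,e(L)\,\varepsilon(S-T_L)\prod_{\alpha\in R_{L,\rm sym}/\Gamma}\kappa_\alpha(B_\alpha).
\end{equation}
Put $\Phi_k=|D_L|^{1/2}Q_k$. By Proposition \ref{pro:log}(5), the discriminants on the group and on the Lie algebra have the same absolute value.

\begin{cor}\label{cor:point}
The function $S\Phi=\sum_{k_H'}\Phi^{L_H}_{k_H'}$ is stable. For regular semisimple $Y\in\fl_{0+}$,
\[
\sum_{Y_H}\Delta(Y_H,Y)\,S\Phi(Y_H)=e(L)\,\varepsilon(T_{L_H}-T_L)\prod_{\alpha\in(R_L\sm R_H)_{\rm sym}/\Gamma}\kappa_\alpha(B_\alpha)\cdot\sum_{k'}\Delta^\circ(k')\Phi^L_{k'}(Y),
\]
where $Y_H$ runs over the stable classes related to $Y$. In particular, $e(L)\sum_{k'}\Phi^L_{k'}$ takes equal values at stably conjugate elements of inner forms of $L$.
\end{cor}
\begin{proof}
For the first claim apply Theorem \ref{thm:main} to the model $L_H$, with $s=1$ and $\psi=0$. The formula then follows from the Weyl integration formula and \eqref{eq:weil}. The last claim is the case $s=1$.
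\end{proof}

We shall use the following results on transfer, which hold over every $p$-adic field.
\begin{itemize}
\item[(T1)] Every $\psi\in C^\infty_c(\fl)$ has a matching function $\psi^H$. Moreover $\psi$ and $\psi^H$ match if and only if $\gamma_\Lambda(\fl)\cF\psi$ and $\gamma_\Lambda(\fl_H)\cF\psi^H$ match \cite{Wal97,Wal06,Ngo10}.
\item[(T2)] Consider a pair of related semisimple elements, in the groups or in the Lie algebras, with connected centralizers $M_H$ and $M$, where $M_H$ is quasi-split. Write nearby pairs in exponential, respectively additive, coordinates $(Y_H,Y)\in\fm_H\times\fm$, and restrict to pairs that are related for $(M_H,M)$. Then the quotient of the transfer factor by a transfer factor for $(\fm_H,\fm)$ has a limit as $(Y_H,Y)\to0$ \cite[Theorem 1.6.A]{LS90}.
\end{itemize}

\numberwithin{equation}{subsection}
\section{Applications of Theorem \ref{thm:main}}

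\subsection{The character formula}\label{sub:char}

Let $j:S\to G$ be the inclusion and $K=K^G_j$. The group $P=G^0_{x,0+}J^1\cdots J^d$ is a normal pro-$p$ subgroup of $K$. By induction in stages, the representation $\pi_j$ attached to $(S,\theta)$ by the twisted Yu construction is compactly induced from a representation of $K$ with character
\[
\chi_K=\chi_{-1}\cdot\epsilon\cdot w^G_j.
\]
Here $\epsilon$ is the sign character of \cite[Theorem 4.1.13]{FKS}, and $\chi_{-1}$ is the character of the Deligne--Lusztig representation of $K/P$ attached to $\phi_{-1}$. We extend $\chi_K$ by zero. In this subsection $\Delta_{II}$ is formed with the data $a$ and $\chi''$ of \cite[Notation 4.3.4]{FKS}.

Call an element \emph{absolutely semisimple} if its image in the adjoint group has finite order prime to $p$. Let $\delta$ be regular semisimple with centralizer $T$. If $\delta$ is not compact modulo the center, then $\Theta_{\pi_j}(\delta)=0$. Otherwise $\delta=\delta_0\delta_+$ with $\delta_0\in T(F)$ absolutely semisimple and $\delta_+\in T_{0+}$, because $T_{0+}$ surjects onto its analogue in the adjoint group.

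\begin{thm}\label{thm:char}
Let $L$ be the connected centralizer of $\delta_0$. Then
\[
|D_G(\delta)|^{1/2}\Theta_{\pi_j}(\delta)=e(G)e(L)\,\varepsilon(T_G-T_L)\sum_k\Delta_{II}(k^{-1}\delta_0)\,\theta(k^{-1}\delta_0)\,\Phi^L_k(\delta_+),
\]
where $k$ runs over the $L(F)$-conjugacy classes of $G(F)$-conjugates of $j$ with image in $L$.
\end{thm}

For an absolutely semisimple $t\in S(F)$ with connected centralizer $L$, we abbreviate
\[
c(t)=e(G)e(L)\,\varepsilon(T_G-T_L)\,\Delta_{II}(t).
\]

\begin{lem}\label{lem:sign}
For such $t$ and for topologically unipotent $u\in K^L_j$,
\[
(-1)^{\rk G^0-\rk L^0}\,\epsilon(tu)\,w^G_j(tu)=c(t)\,\phi_0(t)\cdots\phi_d(t)\,w_j^L(u).
\]
\end{lem}
\begin{proof}
Write $u=g_0\cdots g_d$ with factors in $L(F)$, and fix $i$. Let $m=g_0\cdots g_i$. The symplectic $\F_p$-space $V$ of $\omega_i$ is the orthogonal sum of $V^t$ and its complement $V'$. Both are stable under $m$, which acts unipotently. By Lemma \ref{lem:special}, the Heisenberg group of $V^t$ and Yu's homomorphism to it are those of the model $L$. Weil representations factor over orthogonal sums \cite[Corollary 2.5]{Ger77}. So $\tr\omega_i(tm\ltimes g_{i+1})$ is the corresponding term for $L$, multiplied by the Weil character of $V'$ at $tm$.

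As $tm$ has no non-zero fixed vector in $V'$, this last value is
\[
\sgn_{\F_p}\bigl((-1)^{\dim V'/2}\det(tm-1\mid V')\bigr)
\]
by \cite[Theorem 4.9.1]{Ger77} or \cite{Tho08}. The determinant does not depend on $m$. The space $V'$ is a sum of copies of the residue fields $\F_\alpha$ of $F_\alpha$, one for each $\Gamma$-orbit of roots $\alpha\in R_{i+1}\sm R_i$ with $\alpha(t)\ne1$ and $r_i/2\in\ord_x(\alpha)$. None of these is ramified symmetric. A pair of opposite asymmetric orbits contributes $\sgn_{\F_\alpha}(\alpha(t))$, and an unramified symmetric orbit contributes $-\sgn_{\F_\alpha^1}(\alpha(t))$. The product over all $i$ is therefore $\tilde e(t)\epsilon_{\sharp,x}(t)$. Here $\epsilon_{\sharp,x}$ is the product of the characters of \cite[Definition 3.1]{FKS}, and $\tilde e(t)$ is $-1$ raised to the number of symmetric orbits that occur.

Finally $\epsilon(tu)=\epsilon(t)$ because $p$ is odd, and
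\[
(-1)^{\rk G^0-\rk L^0}\,\tilde e(t)\,\epsilon_{\sharp,x}(t)\,\epsilon(t)=c(t).
\]
This identity of roots of unity is the equality of (4.3.7) and (4.3.8) in \cite{FKS}. It is deduced there from \cite[Lemma 4.2.7]{FKS} and \cite[Corollary 4.7.6, Lemma 4.9.1]{Kal19}, none of which involves the exponential map.
\end{proof}

\begin{lem}\label{lem:K}
Let $\delta_0\in G(F)$ be absolutely semisimple with connected centralizer $L$, and let $u\in L_{0+}$. Then
\[
\chi_K(\delta_0u)=\sum_kc(k^{-1}\delta_0)\,\theta(k^{-1}\delta_0)\,q^L_k(u),
\]
where $k$ runs over the $K$-conjugates of $j$ with image in $L$, each taken up to $K^L_k$-conjugacy.
\end{lem}
\begin{proof}
Since $K^L_k\subset K$, both sides vanish unless $\delta_0u\in K$, which we assume. A prime-to-$p$ power of $\delta_0$ is central, so $u$ and $\delta_0$ lie in $K$. Let $\ms C$ be the connected centralizer of $\delta_0$ in $\ms G^0$. The full centralizer has component group of order prime to $p$, so $\bar u\in\ms C(\F)$. The Deligne--Lusztig character formula for $K/P$ (\cite[\S3.4]{Kal19}, \cite[\S2]{Kal21}; see also \cite{CO23}) states that
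\begin{equation}\label{eq:DL}
\chi_{-1}(\delta_0u)=(-1)^{\rk G^0-\rk S}\sum_h\phi_{-1}(h^{-1}\delta_0h)\,Q^{\ms C}_{h\ms Sh^{-1}}(\bar u).
\end{equation}
The sum is over those $h\in\ms C(\F)\backslash\ms G^0(\F)$ for which $h^{-1}\delta_0h$ lies in the image of $S(F)$ in $K/P$.

We match the two index sets. Lift such an $h$ to $g\in K$. Then $g^{-1}\delta_0g\in tP$ with $t\in S(F)$, which we may take absolutely semisimple. By the Schur--Zassenhaus theorem, applied in the adjoint group, we can change $g$ by an element of $P$ so that $g^{-1}\delta_0g\in S(F)$. Then $k=\Ad(g)j$ has image in $L$. If $g$ and $g'$ are two such lifts, the quotient of $g^{-1}\delta_0g$ and $g'^{-1}\delta_0g'$ lies in $S_{0+}$ and is absolutely semisimple, hence central. It is also a commutator. The center of $G_{\rm der}$ has order prime to $p$, so the quotient is trivial, and $g'g^{-1}$ lies in the centralizer $P^{\delta_0}$.

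To study one such $k$ we may conjugate and assume $k=j$. The equivariance of $\ell$ and Lemma \ref{lem:special} show that the centralizers of $\delta_0$ in $G^0_{x,0+}$ and in $J^i$ are the corresponding groups for $L$. As $\delta_0$ acts with order prime to $p$, the group $P^{\delta_0}$ is their product. Comparing Lie algebras shows $\ms C=\ms L^0$. Hence the index set of \eqref{eq:DL} is that of the lemma, and $u\in K^L_k$. Since $\epsilon\,w^G_j$ is a class function on $K$, we can evaluate it in the term indexed by $k$ by applying Lemma \ref{lem:sign} to $k$. This gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Let $\psi\in C_c^\infty(L_{0+})$ be supported in a small neighborhood of $\delta_+$, and put
\[
a(g)=\int\psi(u)\chi_K(g^{-1}\delta_0ug)\,du,\qquad g\in G(F)/K.
\]
Apply Lemma \ref{lem:K} to $\Ad(g)j$. As $g$ varies, every $G(F)$-conjugate $k$ of $j$ with image in $L$ occurs exactly once up to $K_k^L$-conjugacy. These embeddings form finitely many $L(F)$-classes. By Theorem \ref{thm:main}(1), the function $a$ has finite support and
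\[
\sum_ga(g)=\sum_kc(k^{-1}\delta_0)\,\theta(k^{-1}\delta_0)\,Q^L_k(\psi),
\]
with $k$ as in the theorem.

Let $C\subset G(F)$ be a compact open subgroup with probability measure $dy$. The push-forward of $\psi(u)\,dy\,du$ under the submersion $(y,u)\mapsto y\delta_0uy^{-1}$ is a smooth compactly supported measure on $G(F)$. Its trace on $\pi_j$ is $\int\psi(u)\Theta_{\pi_j}(\delta_0u)\,du$. Computed in the induced model, the same trace is $\sum_g\int_Ca(y^{-1}g)\,dy=\sum_ga(g)$. The theorem follows, since $|D_G(\delta)|=|D_L(\delta_+)|$.
\end{proof}

\subsection{Stability and endoscopy}\label{sub:endo}

Let $G$ be quasi-split and tame with $p\nmid|W|$, and let $\varphi:W_F\to{}^LG$ be a supercuspidal parameter. We recall what we need from \cite[\S4]{Kal21} and \cite[\S4.4]{FKS}. The parameter determines a torus $S$, with a stable class of \emph{admissible} embeddings as an elliptic maximal torus into each inner form of $G$. For tame $\chi$-data, $\varphi$ factors through the associated $L$-embedding ${}^Lj_\chi:{}^LS\to{}^LG$, and so gives a character $\theta_\chi$ of $S(F)$. The product $\Delta_{II}\cdot\theta_\chi$ does not depend on $\chi$. For $\chi=\chi''$ we obtain a non-singular pair $(S,\theta)$. The packet on a rigid inner twist $(G',\xi,z)$ consists of the constituents of the representations $\pi_j$, for admissible $j:S\to G'$.

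Let $\fw$ be the Whittaker datum defined by $\Lambda$ and a pinning of $G$. The pinning and the data $a$ assign to each admissible $j:S\to G$ a splitting invariant in $H^1(\Gamma,S)$ \cite[\S2.3]{LS87}. This is a bijection from the rational classes of such $j$ onto the image of $H^1(\Gamma,S_{\rm sc})$. Let $j_\fw$ be the class with trivial invariant. Under the hypotheses of \cite{FKS} it is the class for which $\pi_j$ is $\fw$-generic \cite[Lemma 6.2.2]{Kal19}, and hence is the base point used there.

Let $\dot s$ lie in the group $[\widehat{\bar S}]^+$ of \cite{Kal16}, with image $s\in\widehat S^\Gamma$. The $\dot s$-character of the packet is
\[
\Theta^{\dot s}_{\varphi,\fw,z}=e(G')\sum_j\langle\inv(j_\fw,j),\dot s\rangle\,\Theta_{\pi_j},
\]
where $j$ runs over the rational classes of admissible embeddings into $G'$. For $\dot s=1$ we write $S\Theta_{\varphi,z}$. Let $H$ be the endoscopic group defined by $(\varphi,\dot s)$. Let $(H_1,\xi_1)$ be a $z$-pair with $H_1$ tame, and $\varphi_1=\xi_1\circ\varphi$. Let $\Delta$ be the transfer factor $\Delta[\dot s,\fw,z]$ of \cite[(5.10)]{Kal16}.

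\begin{thm}\label{thm:endo}
Let $F$ be any finite extension of $\Q_p$, and let $G$ and $\varphi$ be as above.
\begin{enumerate}
\item If $\delta_1,\delta_2$ are stably conjugate strongly regular elements of two rigid inner twists of $G$, with cocycles $z_1,z_2$, then $S\Theta_{\varphi,z_1}(\delta_1)=S\Theta_{\varphi,z_2}(\delta_2)$.
\item For every $\dot s\in[\widehat{\bar S}]^+$, and all functions $f'$ on $G'(F)$ and $f_1$ on $H_1(F)$ with matching orbital integrals,
\[
\Theta^{\dot s}_{\varphi,\fw,z}(f')=S\Theta_{\varphi_1,1}(f_1).
\]
\end{enumerate}
\end{thm}

\begin{proof}
Let $\delta\in G'(F)$ be strongly regular with centralizer $T$. The center of $H$ is anisotropic modulo that of $G$. So if $\delta$ is not compact modulo the center, all the characters vanish at $\delta$ and at the elements related to it. Assume then that $\delta=\delta_0\delta_+$, and let $L$ be the connected centralizer of $\delta_0$.

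\emph{Step 1: stability.} Let $\mathcal A$ be the set of admissible isomorphisms $S\to T$ over $\bar F$. It is a $W$-torsor with an action of $\Gamma$. For $\iota\in\mathcal A$ put $t_\iota=\iota^{-1}\delta_0$ and $R_\iota=\{\alpha\in R:\alpha(t_\iota)=1\}$. The sets $\iota W(R_\iota)$ partition $\mathcal A$, and $t_\iota$ is constant on each of them. They correspond to the $L(\bar F)$-classes of admissible embeddings of $S$ into $L$. Since $S$ is elliptic, the $\Gamma$-stable ones correspond to the $L$-stable classes $\bk$ of admissible $F$-embeddings. Writing $t=t_\iota\in S(F)$, Theorem \ref{thm:char} gives
\begin{equation}\label{eq:LHS}
|D_G(\delta)|^{1/2}\Theta^{\dot s}_{\varphi,\fw,z}(\delta)=\sum_{\bk}e(L)\,\varepsilon(T_G-T_L)\,\Delta^G_{II}(t)\,\theta(t)\sum_{k}\langle\inv(j_\fw,k),\dot s\rangle\,\Phi^L_k(\delta_+),
\end{equation}
where $k$ runs over the rational classes in $\bk$. A stable conjugacy of $\delta$ identifies the sets $\mathcal A$ and induces an inner twist of $L$. For $\dot s=1$, Corollary \ref{cor:point} shows that it preserves each term of the outer sum. This proves (1).

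\emph{Step 2: the packet of $H_1$.} Twisting $\xi_1$ by a central cocycle multiplies $\Delta$ and $S\Theta_{\varphi_1,1}$ by mutually inverse characters of $H_1(F)$, so we may choose $\xi_1$ conveniently. The domain of $\xi_1$ contains ${}^Lj_\chi(W_F)$, hence $1\rtimes P_F$. On the latter, $\xi_1$ is given by a homomorphism $P_F\to Z(\widehat H_1)$. Let $S_1\to S$ be the corresponding maximal torus of $H_1$. By the local Langlands correspondence for tori \cite{Yu09}, the restriction of the character $\Delta_{III_2}$ to $S_1(F)_{0+}$ extends to a character of $H_1(F)$. After twisting by it, the homomorphism above is trivial. Then $\Delta_{III_2}$ has depth zero for every maximal torus and all tame $\chi$-data.

The parameter $\varphi_1$ is supercuspidal with torus $S_1$. Let $\theta_1$ be its character for the restriction of our $\chi$-data to $R_H$. By the definition of $\Delta_{III_2}$, we have $\theta=\Delta_{III_2}\cdot\theta_1$ on $S_1(F)$. Hence $\phi_0,\dots,\phi_d$ are also the positive-depth part of a Howe factorization for $H_1$, with the same $a$-data. The kernel of $H_1\to H$ is an induced torus, so the Green functions of centralizers in $H_1$ are pulled back from those of their images in $H$. Since $\Delta_{II}^H\cdot\theta_1$ does not depend on the $\chi$-data, \eqref{eq:LHS} applies to $H_1$ with these choices.

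By the Weyl integration formula, (2) is equivalent to the equality of \eqref{eq:LHS} with
\begin{equation}\label{eq:RHS}
\sum_\eta\Delta(\eta_1,\delta)\,|D_H(\eta)|^{1/2}\,S\Theta_{\varphi_1,1}(\eta_1).
\end{equation}
Here $\eta$ runs over the stable classes in $H(F)$ related to $\delta$, and $\eta_1$ is a lift of $\eta$.

\emph{Step 3: matching the terms.} As $H$ is quasi-split, the classes $\eta$ correspond to the $\Gamma$-stable subsets $\iota W(R_H)$ of $\mathcal A$. Call the sets $\iota W(R_\iota\cap R_H)$ \emph{cells}. They refine both partitions of $\mathcal A$. By Step 1 for $H_1$, expanding each character in \eqref{eq:RHS} produces a sum over the $\Gamma$-stable cells. Each term may be computed at any representative of the stable class $\eta$.

Every $\Gamma$-stable cell lies in a unique $\bk$. Fix $\bk$, and with it $t$, and choose a lift $t_1\in S_1(F)$ of $t$. Choose an admissible $k_H:S\to H$ such that the connected centralizer $L_H$ of $k_H(t)$ is quasi-split \cite[Lemma 3.3]{Kot82}. Then $(L_H,k_H)$ is the endoscopic model attached to $(L,\bk)$ and $s$. The $\Gamma$-stable cells in $\bk$ correspond to the stable classes $Y_H\in\fl_H$ related to $\ell\delta_+$. By Proposition \ref{pro:log}(1), the class $\eta$ attached to such a cell is represented by $k_H(t)\,\ell^{-1}Y_H$. So the cells in $\bk$ contribute
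\begin{equation}\label{eq:cells}
\varepsilon(T_H-T_{L_H})\,\Delta_{II}^H(t)\,\theta_1(t_1)\sum_{Y_H}\Delta_\fl(Y_H,\ell\delta_+)\,S\Phi(Y_H).
\end{equation}
Here, for related $u_H\in L_{H,0+}$ and $u\in L_{0+}$, we put $\Delta_\fl(\ell u_H,\ell u)=\Delta(k_H(t_1)\tilde u_H,\delta_0u)$, where $\tilde u_H$ is a topologically unipotent lift of $u_H$.

\emph{Step 4: the transfer factor.} We claim that $\Delta_\fl$ is the restriction of a transfer factor for $(\fl_H,\fl)$. Fix a pair of tori and compute $\Delta$ with tame $\chi$-data. By Step 2, only $\Delta_{II}$ varies with $u$. Its factors with $\alpha(\delta_0)\ne1$ are constant. When $\alpha(\delta_0)=1$, a pair of opposite asymmetric orbits contributes $\chi_\alpha(\alpha(u))=1$, and a symmetric orbit contributes $\kappa_\alpha(d\alpha(\ell u)/a_\alpha)$ by Proposition \ref{pro:log}(5). Thus the quotient of $\Delta_\fl$ by a transfer factor for $(\fl_H,\fl)$ is constant on each pair of tori. By (T2) these constants agree, which proves the claim.

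To compute $\Delta_\fl^\circ(k)$ we evaluate $\Delta$ on the torus $S$, using the embedding $j_\fw$ and the data $a$. Then $\Delta_I=1$, and the definition of $\Delta$ reads
\[
\Delta(k_Hy_1,ky)=\varepsilon(T_G-T_H)\,\langle\inv(j_\fw,k),\dot s\rangle\,\frac{\Delta^G_{II}(y)\,\theta(y)}{\Delta^H_{II}(y)\,\theta_1(y_1)}
\]
for $y_1\in S_1(F)$ with strongly regular image $y$. Take $y=tu$ with $u\in S_{0+}$. From \eqref{eq:Delta0} and $a_\alpha=B_\alpha b_\alpha$ we obtain
\[
\Delta_\fl^\circ(k)=\varepsilon(T_G-T_H)\,\langle\inv(j_\fw,k),\dot s\rangle\,\frac{\Delta^G_{II}(t)\,\theta(t)}{\Delta^H_{II}(t)\,\theta_1(t_1)}\prod_{\alpha\in(R_L\sm R_H)_{\rm sym}/\Gamma}\kappa_\alpha(B_\alpha).
\]
Now apply Corollary \ref{cor:point} to \eqref{eq:cells}. The two products of $\kappa_\alpha(B_\alpha)$ cancel, and
\[
\varepsilon(T_H-T_{L_H})\,\varepsilon(T_{L_H}-T_L)\,\varepsilon(T_G-T_H)=\varepsilon(T_G-T_L).
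\]
What remains is the term of \eqref{eq:LHS} indexed by $\bk$.
\end{proof}

\section{Construction of $\ell$ and proof of Theorem \ref{thm:main}}

\subsection{A compatible family of quasi-logarithms}\label{sub:log}

\begin{proof}[Proof of Proposition \ref{pro:log}]
Let $E/F$ be a tame Galois extension that splits $S$, with ring of integers $O_E$. Since $p\nmid|W|$, the lattice $X_*(S)\otimes\Z_p$ is the direct sum of the parts spanned by the coroots and by the cocharacters of the connected center $Z$ of $G$. On the first part take the invariant form for which the short coroots of each component have square length $2$. It is perfect.

On $\mathfrak z$ choose a basis $(e_n)$ that splits the Moy--Prasad filtration, with depths $\tau_n$. Inertia acts on $X_*(Z)_\Q$ by a self-dual representation, so there is an involution $n\mapsto n^*$ with $\tau_n+\tau_{n^*}\in\Z$. Put $B(e_n,e_{n^*})=\varpi^{\tau_n+\tau_{n^*}}$, where $\varpi$ is a uniformizer of $F$, and let the other pairings be zero. We obtain a $W$-invariant form $B$ on $\fs$ that is perfect on $X_*(S)\otimes O_E$. It extends uniquely to an invariant form on each $\fl$, with $B(E_\alpha,E_{-\alpha})=B_\alpha$ whenever $[E_\alpha,E_{-\alpha}]=H_\alpha$. The extension is perfect on Chevalley lattices. This gives (2) over $E$, and over $F$ by tame descent.

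Write $B=\sum b_{mn}\,d\lambda_m\,d\lambda_n$ for a basis $(\lambda_n)$ of $X^*(S)$. The element $\frac12\sum b_{mn}(\lambda_m-1)(\lambda_n-1)$ of $O_E[X^*(S)]$ has a critical point at $1$ with Hessian $B$. Average it over $W$ and over inversion. Then average over $\operatorname{Gal}(E/F)$, with weights the conjugates of an element of $O_E$ of trace $1$. We obtain a $W$-invariant and inversion-invariant $f\in O_E[X^*(S)]$, defined over $F$, with the same critical point and Hessian.

For each model, $f$ extends uniquely to a class function $f_L$ on $L$. Over $E$ we have $f_L=\sum_\rho c_\rho\tr\rho$, where the $\rho$ are Weyl modules and $c_\rho\in O_E$. Define $\ell$ to be the gradient of $f_L$:
\begin{equation}\label{eq:ell}
B(\ell g,Y)=\sum_\rho c_\rho\tr\bigl(\rho(g)\,d\rho(Y)\bigr).
\end{equation}
Then $\ell$ is equivariant and $\ell(g^{-1})=-\ell g$. By invariance and restriction to $\fs$,
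\[
\sum c_\rho\tr d\rho(Y)=0,\qquad\sum c_\rho\tr\bigl(d\rho(Y)d\rho(Y')\bigr)=B(Y,Y').
\]
For $M$ as in (1), equivariance gives $\ell(M)\subset\operatorname{Lie}(M)$, and $f_L|_M=f_M$. This proves (1).

A point $x$ defines a filtration on each Weyl module and on its endomorphisms. Let $\tau>0$, and let $g\in L(E)_{x,\tau}$ correspond to $Z\in\fl(E)_{x,\tau}$ under the Moy--Prasad isomorphism. Then $\rho(g)-1$ has depth at least $\tau$, and $\rho(g)-1-d\rho(Z)$ has depth at least $2\tau$. One checks this on root subgroups and on the torus. The first assertion also holds for $\tau=0$. By \eqref{eq:ell}, $\ell g\equiv Z$ modulo depth $2\tau$, and
\[
B(\ell(gh)-\ell g-\ell h,\,Y)=\sum c_\rho\tr\bigl((\rho(g)-1)(\rho(h)-1)\,d\rho(Y)\bigr).
\]
This gives the estimate in (3). For $\tau=\tau'>0$, the class of $\ell(gh)-\ell g-\ell h$ in $\fl_{x,2\tau:2\tau+}$ is therefore a bilinear function of $\ell g$ and $\ell h$. Its antisymmetrization is the bracket, and it vanishes for $h=g^{-1}$. So it is half the bracket.

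By successive approximation, $\ell:L_{x,0+}\to\fl_{x,0+}$ is a bijection that takes cosets of $L_{x,\tau}$ to cosets of $\fl_{x,\tau}$. Thus $\ell:L_{0+}\to\fl_{0+}$ is a surjective local homeomorphism that preserves Haar measure. If it were not injective, some regular semisimple element would have two preimages. Both would lie in its centralizer $T$, hence in $T_{0+}$, hence in a single $L_{x,0+}$. This is impossible, so (3) holds.

For (4), the $\fn$-component is controlled by (3). For $Y\in\fm$ and $N\in\fn$ we have $\tr(\rho(m)d\rho(N)d\rho(Y))=0$, because the connected center of $M$ has no fixed vectors in $\fn$. Together with $\rho(h)\equiv1+d\rho(\ell h)$ modulo depth $2\tau$, this controls the $\fm$-component.

For (5) we may identify $T$ with $S$ over $\bar F$. We have $B_\alpha\,d\alpha(\ell u)=B(\ell u,H_\alpha)=(\partial_{H_\alpha}f)(u)$. The Laurent polynomial $\partial_{H_\alpha}f$ changes sign under the reflection in $\alpha$. So it equals $(\alpha-1)f_\alpha$ with $f_\alpha\in O_E[X^*(S)]$. The Hessian gives $f_\alpha(1)=B_\alpha$, and so $f_\alpha(u)\equiv B_\alpha$.
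\end{proof}

\subsection{Ascent}\label{sub:asc}

Let $(L,k)$ be a model and $r\ge0$. Let $X\in\fs_{-r}$ be such that $d\alpha(X)$ is zero or has valuation $-r$ for each $\alpha\in R_L$. We identify $X$ with $kX$, write $M$ for its centralizer in $L$, and put
\[
\fn=\fm^\perp,\qquad\cU=X+\fm_{(-r)+},\qquad c_X=|\det(\ad X\mid\fn)|^{1/2}.
\]
The set $\cU$ is open and closed. It is the union of the $M(F)$-conjugates of a compact set, and $|\det(\ad Y\mid\fn)|=c_X^2$ for $Y\in\cU$.

Let $\psi\in C_c^\infty(\fl)$. By Harish-Chandra's compactness lemma \cite[\S15]{Kot05}, the set of $g$ for which $\Ad(g)\cU$ meets the support of $\psi$ is relatively compact modulo $M(F)$. Choose $\beta\in C_c^\infty(L(F))$ with $\int_{M(F)}\beta(gm)\,dm=1$ on this set, and put
\[
\psi_M(Y)=c_X\,1_\cU(Y)\int_{L(F)}\beta(g)\,\psi(\Ad(g)Y)\,dg.
\]
Then $\psi_M\in C_c^\infty(\cU)$, and $\psi_M$ and $\psi$ have the same normalized orbital integrals at regular $Y\in\cU$. For an invariant distribution $D$ on $\fm$ supported in $\cU$, define
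\[
\Asc D(\psi)=D(\psi_M)=c_X\int_{L(F)/M(F)}D\bigl(\psi\circ\Ad(g)|_\fm\bigr)\,dg.
\]

Let $A$ be the maximal split subtorus of $S$, which is central in every model. Call $h\in C_c^\infty(\fl)$ \emph{summable} if, for every $\psi$, the function $g\mapsto\int\psi(\Ad(g)Y)h(Y)\,dY$ has compact support in $L(F)/A(F)$. Let $\Theta_h(\psi)$ be its integral. The Fourier transform, translation by central elements, and multiplication by invariant locally constant functions all preserve summability and commute with $h\mapsto\Theta_h$. The sum \eqref{eq:Q} is finite for all $\psi$ exactly when $q_k$ is summable, and then
\begin{equation}\label{eq:QTheta}
Q_k=\vol(K_k/A(F))^{-1}\,\Theta_{q_k}.
\end{equation}

\begin{lem}\label{lem:summable}
Let $h_M\in C_c^\infty(\cU)$ be summable for $M$. Let $h\in C_c^\infty(\fl)$ be invariant under a compact open subgroup $C\subset L(F)$, and suppose that $\int_\fl\psi h=\int_\fm\psi h_M$ for all $C$-invariant $\psi$. Then $h$ is summable and $\Theta_h=c_X^{-1}\Asc\Theta_{h_M}$.
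\end{lem}
\begin{proof}
For arbitrary $\psi$, the function $g\mapsto\int_\fl\psi(\Ad(g)Y)h(Y)\,dY$ is the right $C$-average of $g\mapsto\int_\fm\psi(\Ad(g)Y)h_M(Y)\,dY$. The latter is supported in $\Omega M(F)$ for a compact set $\Omega$. Only finitely many functions $\psi\circ\Ad(g)$ occur for $g\in\Omega$, so the summability of $h_M$ makes the support compact modulo $A(F)$. Now integrate first over $M(F)/A(F)$ and then over $L(F)/M(F)$.
\end{proof}

The hypothesis of Lemma \ref{lem:summable} will be checked with the following averaging statement.

\begin{lem}\label{lem:mean}
Let $y$ be a point of the building of $M$, and let $Y\in\fm_{y,-r}\cap\cU$. Put $(\tau_0,\Xi)=(r/2,\fm_{y,0})$ if $r>0$, and $(\tau_0,\Xi)=(0+,\fm_{y,0+})$ if $r=0$. If $\psi\in C_c^\infty(\fl)$ is invariant under conjugation by $\ell^{-1}(\fn_{y,\tau_0})$, then $\psi$ has the same mean value on $Y+\Xi+\fn_{y,\tau_0-r}$ as on $Y+\Xi$.
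\end{lem}
\begin{proof}
The map $\ad Y:\fn_{y,\tau:\tau+}\to\fn_{y,\tau-r:(\tau-r)+}$ is bijective for all $\tau$, since $\ad Y$ preserves the filtration up to the shift and has determinant of the same absolute value as $\ad X$. For $\tau\ge\tau_0$ put $\Omega_\tau=Y+\Xi+\fn_{y,\tau-r}$. Let $N\in\fn_{y,\tau}$ and $Y'\in\Omega_{\tau+}$. Then
\[
\Ad(\ell^{-1}N)Y'\equiv Y'+[N,Y']\pmod{\fl_{y,2\tau-r}}.
\]
Both $\fl_{y,2\tau-r}$ and $[N,Y'-Y]$ lie in $\Xi+\fn_{y,(\tau-r)+}$. So $\Ad(\ell^{-1}N)$ maps $\Omega_{\tau+}$ into $\Omega_{\tau+}+[N,Y]$, and onto it because it preserves volume. These translates cover $\Omega_\tau$. Hence $\psi$ has the same mean on $\Omega_\tau$ as on $\Omega_{\tau+}$. Let $\tau$ tend to infinity.
\end{proof}

Suppose that an invariant distribution $D_k$ is attached to each model in some collection, compatibly with isomorphisms of models. We say that $D$ \emph{transfers} for $(L,s)$ if
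\[
\sum_{k'}\Delta^\circ(k')D_{k'}(\psi)=\sum_{k_H'}D_{k_H'}(\psi^H)
\]
for all matching $\psi,\psi^H$. Thus Theorem \ref{thm:main}(2) says that $\gamma_\Lambda Q$ transfers. By (T1), $D$ transfers if and only if $\gamma_\Lambda\cF D$ does.

\begin{lem}\label{lem:asc}
Assume that $\kappa_\alpha(d\alpha(X)/b_\alpha)=1$ for all symmetric $\alpha\in R_L\sm R_M$. Let $D$ be given on the models with roots $R_M$ and $R_M\cap R_H$, and be supported in the corresponding sets $\cU$. Suppose that $D$ transfers for $(M',s)$ whenever $R_{M'}=R_M$, and for $(M',1)$ whenever $R_{M'}=R_M\cap R_H$. Then $\Asc D$ transfers for $(L,s)$.
\end{lem}
\begin{proof}
Choose $k_H$ so that the centralizer $M_H$ of $k_HX$ in $L_H$ is quasi-split, and let $\cU_H\subset\fm_H$ be the corresponding set. Let $X'$ run over representatives of the rational classes in the stable class of $kX$, with centralizers $M'$ and sets $\cU'$. The rational classes $k'$ correspond to the pairs consisting of an $X'$ and an $M'(F)$-class of embeddings $S\to M'$ that send $X$ to $X'$. For fixed $X'$ these embeddings form one stable class.

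Similarly, let $Y_H\in\cU_H$ be $L$-regular. The $L(F)$-classes of elements $Y$ related to $Y_H$ correspond to the pairs consisting of an $X'$ and an $M'(F)$-class of elements $Y\in\cU'$ related to $Y_H$ for $(M_H,M')$. Indeed, $X'$ is the image of $k_HX$ under the admissible isomorphism that sends $Y_H$ to $Y$.

On a fixed pair of tori, the factors of $\Delta(Y_H,Y)$ indexed by roots outside $M'$ are constant for $Y\in\cU'$, because $\ord(d\alpha(Y)/d\alpha(X')-1)>0$. By (T2), it follows that $\Delta$ agrees on these pairs with a transfer factor for $(\fm_H,\fm')$. The two factors have the same numbers $\Delta^\circ(k')$. To see this, take $Y\in X+\fs_{(-r)+}$ in \eqref{eq:Delta0} and use the assumption on $X$.

By (T1) there is a transfer $\psi_{X'}\in C_c^\infty(\fm_H)$ of $\psi_{M'}$. With $SD$ the sum of the distributions $D$ over the stable class of $k_H$ in $M_H$, the hypothesis gives
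\[
\sum_{k'}\Delta^\circ(k')\Asc D_{k'}(\psi)=SD\Bigl(\sum_{X'}\psi_{X'}\Bigr).
\]
The same argument applies to $(L_H,1)$ and $\psi^H$. It expresses $\sum_{k'_H}\Asc D_{k_H'}(\psi^H)$ as $SD(\sum\psi^H_{X_H'})$. The two functions on $\fm_H$ have the same stable orbital integrals. Outside $\cU_H$ both vanish, and on $\cU_H$ the equality is the matching of $\psi$ and $\psi^H$. Their difference therefore matches $0$ for $(M_H,1)$, so $SD$ annihilates it.
\end{proof}

\subsection{The recursion in positive depth}\label{sub:pos}

If $R_L\subset R_i$, let $q_{k,i}$ and $Q_{k,i}$ be defined as in \S\ref{sec:stmt}, using only $\phi_0,\dots,\phi_i$ and $J^1,\dots,J^i$. If $R_L\subset R_0$, let $q_{k,-1}$ and $Q_{k,-1}$ be defined with $w_k=1$. Thus $Q_k=Q_{k,d}$ and $Q_{k,0}=\phi_0Q_{k,-1}$.

\begin{pro}\label{pro:pos}
Let $0\le i<d$ and $R_L\subset R_{i+1}$. Take $X=X_i$ and $r=r_i$, so that $M=L^i$. If $q^M_{k,i}$ is summable, then so is $q^L_{k,i+1}$, the distribution $\cF^{-1}Q^M_{k,i}$ is supported in $\cU$, and
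\[
Q^L_{k,i+1}=\phi_{i+1}\cdot\cF\Asc\cF^{-1}Q^M_{k,i}.
\]
\end{pro}
\begin{proof}
Write $J=J^{i+1}$ and $V=\fn_{x,r/2:r/2+}$. Let $h$ be a function on the topologically unipotent elements of $M_{x,0}$ that satisfies $h(mm')=h(m)\phi_i(m')$ for $m'\in M_{x,r}$. Define a $J$-invariant function on $M_{x,0}J$ by
\[
Ih(mg)=h(m)\tr\omega_i(m\ltimes g).
\]
Then $q^L_{k,i+1}=\phi_{i+1}\cdot Iq^M_{k,i}$. We claim that $\cF^{-1}h$ is supported in $\cU$, and that for $J$-invariant $\psi$
\begin{equation}\label{eq:key}
\int_\fl\psi\cdot\cF^{-1}(Ih)=|V|^{1/2}\int_\fm\psi\cdot\cF^{-1}h.
\end{equation}

By linearity we may assume that $h$ is supported on one coset of $M_{x,0+}$. Its image in the reductive quotient lies in the unipotent radical of a Borel subgroup. So $h$ is supported in $M_{y,0+}$ for a point $y$ of the building of $M$, which we may take so close to $x$ that
\[
\fl_{x,\tau+}\subset\fl_{y,\tau+}\subset\fl_{y,\tau}\subset\fl_{x,\tau}\qquad(\tau=0,\ r/2,\ r).
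\]
By Proposition \ref{pro:log}(3), $h(Z+Z')=h(Z)\Lambda(B(X,Z'))$ for $Z'\in\fm_{y,r}$. Hence $\cF^{-1}h$ is supported in $X+\fm_{y,(-r)+}$ and is invariant under $\fm_{y,0}$.

The image $U$ of $\fn_{y,r/2+}$ in $V$ is isotropic, and $U^\perp$ is the image of $\fn_{y,r/2}$. The group $M_{y,0+}$ preserves $U$ and acts trivially on $U^\perp/U$. We apply \cite[Theorem 2.4(b)]{Ger77}, in the corrected form used in \cite[Lemma 4.1.8]{FKS}; its sign character is trivial on the pro-$p$ group $M_{y,0+}$. It shows that the restriction of $\omega_i$ to $M_{y,0+}\ltimes J$ is induced from the Heisenberg representation of $U^\perp/U$, on which $M_{y,0+}$ acts trivially. The character of that representation is supported on $U\times\mu_p$. By Lemma \ref{lem:special}, $Ih$ is therefore $|V|^{1/2}$ times the $J$-average of the function
\[
h'(mg)=h(m)\Lambda(B(X,\ell g)),\qquad m\in M_{y,0+},\quad\ell g\in\fm_{x,r}+\fn_{y,r/2+}.
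\]

The domain of $h'$ is $M_{y,0+}L_{y,r/2+}$, which $\ell$ maps onto $\fm_{y,0+}+\fn_{y,r/2+}$. Each of its elements can be written as $mg$ with $\ell g\in\fm_{y,r+}+\fn_{y,r/2+}$, and then $h'(mg)=h(m)$. By Proposition \ref{pro:log}(4), the $\fm$-component of $\ell(mg)$ lies in $\ell m+\fm_{y,r+}$. So in the coordinates $\fl=\fm\oplus\fn$ we have
\[
h'=h\otimes1_{\fn_{y,r/2+}},\qquad\cF^{-1}h'=\cF^{-1}h\otimes\frac{1_{\fn_{y,-r/2}}}{\vol(\fn_{y,-r/2})}.
\]
Since $\ell^{-1}(\fn_{y,r/2})\subset J$, Lemma \ref{lem:mean} now gives \eqref{eq:key}.

Lemma \ref{lem:summable} shows that $Iq^M_{k,i}$ is summable, and that its distribution $\Theta$ is
\[
c_X^{-1}|V|^{1/2}\,\cF\Asc\cF^{-1}\Theta_{q^M_{k,i}}.
\]
The quotient of the volumes in \eqref{eq:QTheta} for $L$ and $M$ is $\vol(\fn_{x,r/2})$. The annihilator of $\fn_{x,r/2}$ is $[X,\fn_{x,r/2+}]$, so $\vol(\fn_{x,r/2})^2\,c_X^2/|V|=1$. Thus the constants cancel.
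\end{proof}

\subsection{The recursion in depth zero}\label{sub:zero}

Assume $R_L\subset R_0$, and let $X$ be as in \S\ref{sub:asc} with $r=0$. Let $\ms L\supset\ms M\supset\ms S$ be the reductive quotients at $x$, with Lie algebras $\ms l\supset\ms m\supset\ms s$. Their Weyl groups have order prime to $p$, so $\ms M$ is the full centralizer of the reduction $\bar X$ of $X$. The form $B$ reduces to a non-degenerate form on $\ms l$. The map $\ell$ reduces to an equivariant morphism $\bar\ell:\ms L\to\ms l$ whose differential at $1$ is the identity, that is, a quasi-logarithm in the sense of \cite{KV06}.

For any $Z\in\ms s(\F)$ with centralizer $\ms L_Z$, let $R_Z$ be the invariant function on $\ms l(\F)$ that takes the value $Q^{\ms L_Z}_{\ms S}(u)$ at $Z+\bar\ell u$, for unipotent $u\in\ms L_Z(\F)$, and vanishes off the conjugates of these elements. The next lemma is due to Springer and Kazhdan for regular $Z$ (see \cite[Theorem A.1]{KV06}). In general it is a case of Letellier's commutation formula \cite{Let05}. We recall the argument, because we need it with no lower bound on the size of $\F$.

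\begin{lem}\label{lem:springer}
For unipotent $u\in\ms L(\F)$, the unitary Fourier transform of $R_Z$ takes at $\bar\ell u$ the value $(-1)^{\rk\ms L-\rk\ms S}|\ms s(\F)|^{-1/2}Q^{\ms L}_{\ms S}(u)$.
\end{lem}
\begin{proof}
By the description of Green functions through the Springer resolution (\cite{Lus90,Sho95}, \cite[Appendix A]{KV06}), the function $R(Y,Z)=R_Z(Y)$ is the trace function of the intersection complex of $\ms l\times_{\ms l/\!/\ms L}\ms s\subset\ms l\times\ms s$. Over $\bar\F$ choose a Borel subgroup $\ms B\supset\ms S$ with nilpotent radical $\ms u$. The complex is the direct image of the constant sheaf on
\[
\{(Y,Z,g\ms B):\Ad(g)^{-1}Y\in Z+\ms u\}.
\]
This vector bundle over $\ms L/\ms B$ is its own orthogonal complement for $B\oplus(-B)$. So the complex is geometrically isomorphic to its Fourier--Deligne transform. As it is geometrically simple, $R$ is an eigenfunction of the unitary Fourier transform in both variables.

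By \cite[\S7]{DL76}, we have $\sum_YR_Z(Y)=|\ms L(\F)|/|\ms S(\F)|$ for every $Z$, and
\[
R(0,0)=(-1)^{\rk\ms L-\rk\ms S}|\ms L(\F)|_{p'}/|\ms S(\F)|.
\]
Evaluating at the origin shows that the eigenvalue is $(-1)^{\rk\ms L-\rk\ms S}$. Now invert the transform in $Z$, and note that $R(\bar\ell u,Z)=0$ for $Z\ne0$.
\end{proof}

\begin{pro}\label{pro:zero}
If $q^M_{k,-1}$ is summable, then so is $q^L_{k,-1}$, and
\[
Q^L_{k,-1}=|\ms s(\F)|^{1/2}\,1_{\fl_{0+}}\cdot\cF\Asc\bigl((-1)^{\rk M-\rk S}\,Q^M_{k,-1}(\,\cdot-X)\bigr).
\]
\end{pro}
\begin{proof}
Let $h$ be the inflation of $R_{\bar X}$ to $\fl_{x,0}$. Inflation carries the unitary Fourier transform to $\cF$. So Lemma \ref{lem:springer} says that $q^L_{k,-1}=|\ms s(\F)|^{1/2}\,1_{\fl_{0+}}\cF h$.

The support of $R_{\bar X}$ lies in the disjoint union of $[\ms L(\F):\ms M(\F)]$ conjugates of the set of sums of $\bar X$ and a nilpotent element of $\ms m(\F)$. Hence for $L_{x,0}$-invariant $\psi$, Lemma \ref{lem:mean} gives
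\[
\int_\fl\psi h=[\ms L(\F):\ms M(\F)]\vol(\fn_{x,0+})\,(-1)^{\rk M-\rk S}\int_\fm\psi(Y)\,q^M_{k,-1}(Y-X)\,dY.
\]
The positive constant equals $\vol(L_{x,0})/\vol(M_{x,0})$, which is the quotient of the volumes in \eqref{eq:QTheta}. Since $c_X=1$, Lemma \ref{lem:summable} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We prove the theorem for $Q_{k,i}$ by induction on $i$, for all models and all $s$ at once. Observe first that transfer is preserved under multiplication by $1_{\fl_{0+}}$ or by $\phi_i$. These functions are locally constant and, by Proposition \ref{pro:log}(1), take equal values at related elements. Observe also that $\cF\Asc D$ is always a locally integrable function that is locally constant on the regular semisimple set. This holds by \cite[Theorem 4.4]{HC99}, because the support of $\Asc D$ lies in the conjugates of a compact set.

Let $i=-1$, so that $R_L\subset R_0$. We argue by induction on $|R_L|$. If $R_L$ is empty, then $L=L_H=S$ and $Q_{k,-1}=1_{S_{0+}}$, and there is nothing to prove.

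Otherwise choose $\alpha\in R_L$. Inertia preserves a positive system, so $d\alpha$ takes the value $1$ or $2$ on the sum of the $H_\beta$ over the inertia orbit of $\alpha$. Thus $d\alpha$ is non-zero on $\ms s\otimes\bar\F$, and there is $X'\in\fs_0$ with $d\alpha(X')$ a unit. Let $X$ be the average of $X'$ under the group generated by the reflections in those $\beta\in R_L$ with $\ord d\beta(X')>0$. Then $X\in X'+\fs_{0+}$, and each $d\beta(X)$ with $\beta\in R_L$ is zero or a unit. So \S\ref{sub:zero} applies to $X$, both for $L$ and for $L_H$, and $R_M\subsetneq R_L$. Part (1) now follows from Proposition \ref{pro:zero}.

The symmetric roots in $R_0$ are unramified, so $\kappa_\beta$ is trivial on units for these roots. In particular $X$ satisfies the assumption of Lemma \ref{lem:asc}. For any model $M'$ with roots in $R_0$ we have $\varepsilon(S-T_{M'})=(-1)^{\rk S-\rk T_{M'}}$ by \cite[Lemma 4.9.1]{Kal19}, and $e(M')=(-1)^{\rk M'-\rk T_{M'}}$. Hence \eqref{eq:weil} becomes
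\[
\gamma_\Lambda(\fm')=\gamma_\Lambda(\fs)\,(-1)^{\rk M'-\rk S}.
\]
The inductive hypothesis therefore says that $(-1)^{\rk M'-\rk S}Q^{M'}_{k,-1}$ transfers, for the models that occur in Lemma \ref{lem:asc}. So does its translate by the central element $X$, and then, by that lemma, so does the ascent of the translate. By (T1) and Proposition \ref{pro:zero}, $\gamma_\Lambda Q_{k,-1}$ transfers for $(L,s)$. This settles $i=-1$, and multiplication by $\phi_0$ settles $i=0$.

Now assume the theorem for some $i$ with $0\le i<d$, and let $R_L\subset R_{i+1}$. Part (1) follows from Proposition \ref{pro:pos}. By the inductive hypothesis and (T1), $\cF^{-1}Q_{k,i}$ transfers for all models with roots in $R_i$. Lemma \ref{lem:asc} applies to $X=X_i$, because $d\alpha(X_i)=b_\alpha$ for $\alpha\in R_L\sm R_i$. So $\Asc\cF^{-1}Q_{k,i}$ transfers for $(L,s)$. By (T1) and Proposition \ref{pro:pos}, so does $\gamma_\Lambda Q_{k,i+1}$. The case $i=d$ is Theorem \ref{thm:main}. \qed

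\end{document}
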